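\documentclass[tbtags,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}
\newcommand{\F}{\mathcal F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sB}{\mathsf B}
\newcommand{\La}{\Lambda}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[$C_2$-cofiniteness of the higher-rank triplet algebras]{Singular vectors, symmetric superpolynomials and the $C_2$-cofiniteness of the higher-rank triplet algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The triplet algebra and its $N=1$ analogue are built from the singular vectors that screening charges create in Fock spaces. Feigin and Tipunin extended this construction to higher rank. The resulting vertex algebras have been expected to be $C_2$-cofinite, with simple modules labelled by the discriminant group of a lattice. We prove both statements for every irreducible root system and every value of the integer parameter $p$, and also for the superalgebras associated with $\mathfrak{osp}(1|2\ell)$. We show in addition that all these algebras are simple and self-dual. A product formula for a specialization of the singular vectors presents the algebra as a quotient of a lattice module. Modulo $C_2$, the Fock spaces of this module reduce to symmetric superpolynomials in finitely many variables, on which the Virasoro modes define a holonomic system.
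\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview of earlier results}
When a Fock space is identified with a ring of symmetric functions, the singular vectors created by screening charges become explicit polynomials. They are rectangular Jack polynomials for the Virasoro algebra \cite{MY,RW}. For the $N=1$ superconformal algebra, Blondeau-Fournier, Mathieu, Ridout and Wood \cite{BMRW} expressed them through Jack superpolynomials. A principal use of such formulas is to determine the spectrum of a chiral algebra, since specializing the polynomials yields relations in Zhu's algebra. This was done for the triplet algebras in \cite{TW} and for the minimal models in \cite{RW,BMRW2}. In all these cases there is a single free boson.

With several bosons, the corresponding problem concerns the higher-rank triplet algebras $\mathcal W(p)_Q$ of Feigin and Tipunin \cite{FT}. These are the main candidates for logarithmic conformal field theories with a finite spectrum. It has been conjectured that they are $C_2$-cofinite and that their simple modules are labelled by the discriminant group of the underlying lattice; see \cite{FT,AM3}. These properties are the starting point of the expected equivalence between their modules and those of a small quantum group \cite{FT,Len}.

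In rank one, $C_2$-cofiniteness is due to Carqueville and Flohr \cite{CF} and to Adamovi\'c and Milas \cite{AM1}. The latter authors also classified the simple modules and treated the $N=1$ triplet \cite{AM2}. Abe \cite{Abe} dealt with the even part of the symplectic fermions, which is a higher-rank member of the family \cite{FL}. For simply-laced root systems, Sugimoto proved that the geometric definition of \cite{FT} agrees with the definition as a kernel of screening charges \cite{Sug1}. He also proved simplicity when $p\ge h-1$, where $h$ is the Coxeter number \cite{Sug2}. Li and Sugimoto \cite{LS} extended this theory to the other root systems and to $\mathfrak{osp}(1|2\ell)$. To our knowledge, $C_2$-cofiniteness and the classification of simple modules have remained open outside rank one and special cases of the kind just mentioned. The rank-one proofs start from explicit strong generators and compute relations among them, and no such presentation is available in general.

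\subsection{The main result}
Let $\La$ be the root lattice of an irreducible root system of rank $\ell$, rescaled by a positive integer $p$ as in Section~\ref{sroots}. Let $A$ be its lattice vertex algebra, with a free fermion adjoined in the super case. The screening charges generate an action on $A$ of a Borel subgroup $\sB$ of the adjoint group $\sG$. The Feigin--Tipunin algebra is
\[
V=H^0(\sG/\sB,\ \sG\times_{\sB}A).
\]
The simple $A$-modules, which we call lattice modules, are denoted by $A^{[\mu]}$, with $\mu\in\La^*/\La$. In the super case, all modules are in the Neveu--Schwarz sector and are considered up to parity.

\begin{theorem}\label{main}
The following hold for every irreducible root system and every $p\ge1$, and for the superalgebras of type $\mathfrak{osp}(1|2\ell)$ for every $\ell\ge1$ and every odd $p\ge 1$.
\begin{enumerate}
\item $V$ is a simple, self-dual subalgebra of $A$, of CFT type.
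\item $V$ is $C_2$-cofinite.
\item Each $A^{[\mu]}$ has a unique simple $V$-submodule $X_\mu$. The $X_\mu$, $\mu\in\La^*/\La$, are pairwise non-isomorphic, and every simple $V$-module is isomorphic to one of them.
\item If $p\ge2$, then $V$ is not rational.
\end{enumerate}
\end{theorem}

There are thus $p^\ell\det C$ simple modules in the simply-laced case, where $C$ is the Cartan matrix, and $p^\ell$ in the super case. In the bosonic case, general theorems now apply. The $V$-modules form a finite braided tensor category \cite{Hua}, and their pseudo-trace functions span a representation of the modular group \cite{Miy}. The method also gives a $C_2$-cofiniteness criterion for other subalgebras of lattice vertex algebras (Proposition~\ref{criterion}). We do not prove the equivalence with quantum group modules, and we do not classify the Ramond-twisted modules.

\subsection{Schematic version of the argument}
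No generators or relations of $V$ are needed.
\begin{enumerate}
\item We evaluate the singular vectors that are highest-weight vectors for $\sG$ under the specialization used in \cite{TW,RW,BMRW2}. The result is a product over the positive roots. It is obtained one reflection at a time, as in the Gindikin--Karpelevich formula.
\item This product does not vanish at the relevant points. It follows that $V$ is simple and self-dual. Dualizing $V\subset A$ then presents $V$ as a \emph{quotient} of a lattice module.
\item $V$ contains the vertex operators whose momenta lie in a cone. Modulo $C_2$, they truncate each Fock space to symmetric superpolynomials in finitely many variables. This is close in spirit to the functional models of Feigin and Stoyanovsky \cite{FS}.
\item On these polynomials, the modes $L_{-n}$ with $n\ge3$ act as first-order operators forming a holonomic system, so their cokernel is finite-dimensional. This is a variant of the finiteness theorem of Feigin and Fuchs for products of tensor densities \cite{FFu1}.
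\item The two-point function of the adjoint multiplet is rational on every module. This forces the highest weights to lie in $\La^*$. An averaging argument then identifies the module.
\end{enumerate}

\subsection{Organization of the article}
Section~\ref{Sdef} defines $V$. Steps (1) and (2) are carried out in Section~\ref{Ssing}, steps (3) and (4) in Section~\ref{SC2}, and step (5) in Section~\ref{Sspec}. Appendix~\ref{App} determines the Zhu algebra of the invariant subalgebra $V^{\sG}$, which is needed only for step (5).

\section{Triplet algebras from screening charges}\label{Sdef}

\subsection{Root data}\label{sroots}
Let $\Delta$ be an irreducible reduced root system with simple roots $\beta_1,\dots,\beta_\ell$, positive roots $\Delta_+$ and Weyl group $W$. Let $\La$ be its root lattice, $\La_+$ the set of dominant elements of $\La$, and $\h=\La\otimes\C$. We write $\alpha^\vee=2\alpha/(\alpha,\alpha)$. The scalar product is fixed in one of two ways.
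\begin{itemize}
\item[(B)] $\Delta$ is of any type, and its shortest roots have $(\alpha,\alpha)=2p$. We put $p_\alpha=(\alpha,\alpha)/2$. All simple roots are called bosonic.
\item[(F)] $\Delta$ is of type $B_\ell$ with $\ell\ge1$, and $p$ is odd. In an orthonormal basis, $\beta_i=\sqrt p\,(\epsilon_i-\epsilon_{i+1})$ for $i<\ell$ and $\beta_\ell=\sqrt p\,\epsilon_\ell$. We put $p_\alpha=p$ for all $\alpha$. The root $\beta_\ell$ is called fermionic and the other simple roots bosonic.
\end{itemize}
Case (F) is the super case of Theorem~\ref{main}. In both cases $\La$ is integral and positive definite. Define a dominant vector $\varrho\in\La^*$ by $(\varrho,\beta_i)=p_{\beta_i}-1$ if $\beta_i$ is bosonic and $(\varrho,\beta_i)=(p-1)/2$ if it is fermionic. Put
\begin{equation}
h_\nu=\tfrac12(\nu,\nu)-(\nu,\varrho),\qquad w\cdot\mu=\varrho+w(\mu-\varrho).
\end{equation}
Then $h_{\beta_i}=1$ for a bosonic root and $h_{\beta_i}=\frac12$ for the fermionic one.

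We call $\mu\in\La^*$ \emph{antidominant} if $(\alpha,\mu-\varrho)\le0$ for all $\alpha\in\Delta_+$. For instance, $0$ is antidominant. Every shifted $W$-orbit in $\La^*$ contains an antidominant element, and so does every coset of $\La$.

\subsection{Free field representation}
We take bosons $a(z)=\sum a_nz^{-n-1}$, $a\in\h$, with $[a_m,a'_n]=m(a,a')\delta_{m,-n}$. In case (F) we add a fermion $b(z)=\sum_{r\in\Z+1/2}b_rz^{-r-1/2}$, with $\{b_r,b_s\}=\delta_{r,-s}$. In case (B), everything involving $b$ is to be omitted. With $a^i$ an orthonormal basis of $\h$, the stress-energy tensor is
\begin{equation}
T(z)=\tfrac12\sum_i:\!a^i(z)a^i(z)\!:+\,\partial\varrho(z)+\tfrac12:\!\partial b(z)\,b(z)\!:.
\end{equation}
The Fock module $\F_\nu$ of momentum $\nu$ has a highest-weight vector $\ket\nu$ of conformal weight $h_\nu$. We identify its elements with polynomials in the negative modes. A vector of $\F_\nu$ has \emph{grade} $d$ if its conformal weight is $h_\nu+d$. Note that
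\begin{equation}\label{L1a}
L_1a_{-1}\ket0=-2(\varrho,a)\ket0 .
\end{equation}

For $\mu\in\La^*$, let $A^{[\mu]}=\bigoplus_{\nu\in\mu+\La}\F_\nu$. Then $A=A^{[0]}$ is a vertex operator (super)algebra whose simple modules are the $A^{[\mu]}$ \cite{Dong,DL}. For $\gamma\in\La$, the vertex operator of $\ket\gamma$ maps $\F_\nu$ to $\F_{\nu+\gamma}$ by
\begin{equation}\label{vo}
Y(\ket\gamma,z)=\pm z^{(\gamma,\nu)}E^-_\gamma(z)E^+_\gamma(z),\qquad
E^\mp_\gamma(z)=\exp\Bigl(\pm\sum_{n>0}\frac{\gamma_{\mp n}}{n}z^{\pm n}\Bigr).
\end{equation}
The overall sign comes from the cocycle and the parity. We never need its value.

\subsection{Screening charges}
Let $S_i=\ket{\beta_i}$ if $\beta_i$ is bosonic and $S_i=b_{-1/2}\ket{\beta_i}$ if it is fermionic. These are even primary vectors of conformal weight $1$. The screening charges
\[
Q_i=\Res_zY(S_i,z)
\]
are therefore even derivations of $A$ and of its modules, and they commute with the $L_n$. In case (F) with $\ell=1$, $Q_1$ is the charge $Q_+$ of \cite{BMRW} at $t=p$.

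\begin{lemma}\label{weights}
Let $\nu\in\La$ and suppose that $n=-(\nu,\beta_i^\vee)\ge0$. If $u\in\F_\nu$ has grade less than $(n+1)h_{\beta_i}$, then $Q_i^{n+1}u=0$.
\end{lemma}

\begin{proof}
$Q_i$ preserves conformal weights, and $h_{\nu+(n+1)\beta_i}-h_\nu=(n+1)h_{\beta_i}$.
\end{proof}

Since $[Q_i,u_{(0)}]=(Q_iu)_{(0)}$, the lemma applied to $u=S_j$ gives the Serre relations for the $Q_i$. These operators are nilpotent on each $L_0$-eigenspace of $A$, because the eigenspaces are finite-dimensional. Let $\sG$ be the adjoint group with root system $\Delta$ and let $\sB$ be its positive Borel subgroup. Then $\sB$ acts on $A$ by automorphisms fixing $T$. The maximal torus acts through the momentum, and the positive Chevalley generators act as the $Q_i$.

\subsection{The algebra $V$}
Following \cite{FT,LS}, we define
\begin{equation}
V=\{\varphi\colon\sG\to A\text{ regular}\ :\ \varphi(xg)=x\varphi(g)\text{ for }x\in\sB,\ g\in\sG\},
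\end{equation}
with pointwise operations. The group $\sG$ acts on $V$ by automorphisms, through right translation. The map $\ev(\varphi)=\varphi(1)$ is a $\sB$-equivariant homomorphism $V\to A$. We write $V_\nu$ for the space of $\sG$-weight $\nu$, so that $\ev(V_\nu)\subset\F_\nu$.

For simply-laced $\Delta$ and $p\ge2$, the map $\ev$ identifies $V$ with the joint kernel of the screening charges of momenta $-\beta_i/p$ \cite{Sug1}. This is the other usual definition of $\mathcal W(p)_Q$. We shall not use this result.

Let $V^-\subset V$ be the subalgebra spanned by the lowest-weight vectors for $\sG$. The irreducible $\sG$-module of lowest weight $-\gamma$ is generated under the $Q_i$ by its lowest vector, subject only to the relations in \eqref{Vminus} below. By Frobenius reciprocity, $\ev$ therefore restricts to an isomorphism
\begin{equation}\label{Vminus}
V^-\cong\bigoplus_{\gamma\in\La_+}\bigl\{u\in\F_{-\gamma}\ :\ Q_i^{(\gamma,\beta_i^\vee)+1}u=0\text{ for all }i\bigr\}.
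\end{equation}
We identify the two sides. In particular $V^{\sG}=\bigcap_i\ker Q_i|_{\F_0}$.

Fix a basis $\gamma_1,\dots,\gamma_\ell$ of $\h$ consisting of regular dominant elements of $2\La$. By Lemma~\ref{weights}, $V^-$ contains $\ket{-\gamma}$ for all $\gamma\in\La_+$, and it contains the set
\begin{equation}
\mathcal E=\bigl\{\ket{-\gamma_1},\dots,\ket{-\gamma_\ell},\ b_{-1/2}\ket{-\gamma_1}\bigr\}.
\end{equation}

\begin{lemma}\label{cft}
$V$ is of CFT type, and $L_1$ annihilates its vectors of conformal weight $1$.
\end{lemma}

\begin{proof}
We have $h_{-\gamma}>0$ for $0\ne\gamma\in\La_+$. By \eqref{Vminus}, the conformal weights of $V$ are non-negative, their multiplicities are finite, and weight $0$ is spanned by the vacuum. Since $L_1$ commutes with $\sG$, it can be non-zero in weight $1$ only on $\sG$-invariant vectors. These have the form $a_{-1}\ket0$. As $Q_ia_{-1}\ket0=-(a,\beta_i)S_i$, invariance forces $a=0$.
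\end{proof}

By Li's theorem \cite{Li} (see \cite{Sch} for superalgebras), $V$ carries a unique invariant bilinear form for which the vacuum has norm $1$. By uniqueness the form is $\sG$-invariant. Its radical is the largest proper ideal of $V$.

\section{The singular vectors}\label{Ssing}

\subsection{A specialization}
For $u\in\F_\nu$, let $\phi_u(\mu)$ be the polynomial in $\mu\in\h$ obtained by substituting
\begin{equation}\label{spec}
a_{-n}\mapsto(-1)^{n-1}(a,\mu),\qquad b_{-r}\mapsto0
\end{equation}
into $u$. For $\nu\in\La$ and $\mu\in\La^*$, the coefficient of $\ket{\mu+\nu}$ in $Y(u,1)\ket\mu$ is $\pm\phi_u(\mu)$. If $\nu=0$, this holds with the sign $+$ and for all $\mu\in\h$. Under \eqref{spec},
\begin{equation}\label{specE}
E^-_\gamma(z)\mapsto(1+z)^{(\gamma,\mu)},\qquad\sum_{n>0}a_{-n}z^{n-1}\mapsto\frac{(a,\mu)}{1+z}.
\end{equation}

\subsection{The effect of one reflection}

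\begin{lemma}\label{reflect}
Let $\beta=\beta_i$ and $Q=Q_i$, and let $s$ be the reflection in $\beta$. Let $u\in\F_\nu$ be homogeneous, with $\nu\in\La$ and $n=-(\nu,\beta^\vee)\ge0$. If $Q^{n+1}u=0$, then
\begin{equation}\label{refl}
\phi_{Q^nu}(\mu)=C\,\phi_u(s\cdot\mu)\prod_{\substack{0<j<-(\beta,\nu)\\ p_\beta\nmid j}}\bigl((\beta,\mu-\varrho)+j\bigr)
\end{equation}
for a constant $C\ne0$. If $\nu=0$, then $C=1$.
\end{lemma}

\begin{proof}
Take $\mu\in\La^*$ such that $k=(\mu-\varrho,\beta^\vee)$ is a non-negative integer. Such $\mu$ are Zariski dense in $\h$. Put $y=(\beta,\mu-\varrho)$ and $\mu_0=s\cdot\mu=\mu-k\beta$. We have $h_{\mu_0}=h_\mu<h_{\mu+\beta}$. Hence
\[
Q^k\ket{\mu_0}=\pm c_k\ket\mu,\qquad Q^{k+1}\ket{\mu_0}=0,
\]
where the number $c_k$ depends only on $k$. The same holds for $\mu_0+\nu$, with $k+n$ in place of $k$. By the Leibniz rule,
\[
Q^{k+n}\,Y(u,z)\ket{\mu_0}=\binom{k+n}{n}Y(Q^nu,z)\,Q^k\ket{\mu_0}.
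\]
Comparing the coefficients of $\ket{\mu+\nu+n\beta}$ gives
\begin{equation}\label{ck}
c_{k+n}\,\phi_u(s\cdot\mu)=\pm\binom{k+n}{n}c_k\,\phi_{Q^nu}(\mu).
\end{equation}
No sign appears when $\nu=0$. It remains to compute $c_k$.

Suppose that $\beta$ is bosonic and write $q=p_\beta$, so that $y=kq$. By \eqref{vo}, $c_k$ is, up to sign, the constant term of $\prod_{1\le a\ne c\le k}(1-t_a/t_c)^q$. This equals $(kq)!/q!^k$ by Dyson's identity \cite{FW}. Thus
\[
\frac{c_{k+n}}{\binom{k+n}{n}c_k}=\pm\frac{n!\,q^n}{q!^n}\prod_{0<j<nq,\ q\nmid j}(y+j).
\]

Suppose that $\beta$ is fermionic and write $p=2m+1$. Now $k$ and $n$ are even, and $y=kp/2$. We first treat $u=\ket{-\beta}$, for which $n=2$. We have
\[
Q^2\ket{-\beta}=\pm\Res_{t_1,t_2}\,\frac{(t_1-t_2)^p}{(t_1t_2)^p}\,b(t_1)b(t_2)\,E^-_\beta(t_1)E^-_\beta(t_2)\ket\beta .
\]
Under \eqref{spec}, only the contraction $1/(t_1-t_2)$ of the two fermions survives. Let $x=(\beta,\mu)=y+m$. Then \eqref{specE} and Dixon's identity give
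\[
\pm\phi_{Q^2\ket{-\beta}}(\mu)=\sum_j(-1)^{j+m}\binom{2m}{j}\binom xj\binom x{2m-j}=\frac1{m!^2}\prod_{j=1}^{p-1}(y+j).
\]
Since $\phi_{\ket{-\beta}}=1$, equation \eqref{ck} becomes
\[
\frac{c_{k+2}}{(k+2)!}=\pm\frac{c_k}{k!}\cdot\frac{1}{2\,m!^2}\prod_{j=1}^{p-1}\Bigl(\frac{kp}{2}+j\Bigr).
\]
As $c_0=1$, no $c_k$ vanishes. Iterating $n/2$ times shows that $c_{k+n}/\bigl(\binom{k+n}nc_k\bigr)$ is, up to sign, a non-zero constant times $\prod(y+j)$, taken over $0<j<np/2$ with $p\nmid j$.

In both cases, the squares of the two sides of \eqref{refl} agree on a Zariski dense set, for a suitable $C\neq0$. The two polynomials therefore agree up to a global sign, which we absorb into $C$.
\end{proof}

\subsection{The product formula}
Let $w_0$ be the longest element of $W$. For $\gamma\in\La_+$, let $U_\gamma\subset V$ be the irreducible $\sG$-module with lowest vector $\ket{w_0\gamma}$. Let $\chi_\gamma$ be its highest vector, which has momentum $\gamma$.

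\begin{proposition}\label{product}
There is a constant $C\ne0$ such that
\begin{equation}\label{prod}
\phi_{\ev\chi_\gamma}(\mu)=C\prod_{\alpha\in\Delta_+}\ \prod_{\substack{0<j<(\alpha,\gamma)\\ p_\alpha\nmid j}}\bigl((\alpha,\mu-\varrho)+j\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Choose a reduced word $w_0=s_{i_1}\cdots s_{i_N}$. The roots $\alpha_k=s_{i_1}\cdots s_{i_{k-1}}\beta_{i_k}$ run once through $\Delta_+$. Put $\nu_k=s_{i_k}\cdots s_{i_1}\gamma$, so that $\nu_0=\gamma$, $\nu_N=w_0\gamma$ and $-(\beta_{i_k},\nu_k)=(\alpha_k,\gamma)$.

Let $u_k$ be the image under $\ev$ of an extremal vector of weight $\nu_k$ in $U_\gamma$, and let $n_k=(\gamma,\alpha_k^\vee)$. These vectors can be normalized so that
\[
u_N=\ket{w_0\gamma},\qquad u_{k-1}=Q_{i_k}^{n_k}u_k,\qquad Q_{i_k}^{n_k+1}u_k=0 .
\]
Apply Lemma~\ref{reflect} for $k=1,\dots,N$ in turn. The $k$-th product is evaluated at
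\[
\bigl(\beta_{i_k},\,s_{i_{k-1}}\cdots s_{i_1}(\mu-\varrho)\bigr)=(\alpha_k,\mu-\varrho),
\]
and the recursion ends with $\phi_{u_N}=1$.
\end{proof}

\begin{corollary}\label{back}
Let $\mu\in\La^*$ be antidominant and let $\gamma\in\La_+$. Then some mode of $\ev\chi_\gamma$ maps $\ket{\mu-\gamma}$ to a non-zero multiple of $\ket\mu$.
\end{corollary}

\begin{proof}
At $\mu-\gamma$, each factor of \eqref{prod} equals $(\alpha,\mu-\varrho)-(\alpha,\gamma)+j$, which is negative.
\end{proof}

\subsection{Simplicity}
The corollary lets us return from a distant Fock highest-weight vector. The next lemma shows that such a vector can always be reached.

\begin{lemma}\label{reach}
Let $M\subset A^{[\mu]}$ be a non-zero subspace that is stable under $L_0$ and under the modes of the elements of $\mathcal E$. Then $M$ contains $\ket\nu$ for some $\nu$.
\end{lemma}

\begin{proof}
Take an $L_0$-eigenvector $v=\sum_\nu v_\nu$ in $M$, the sum being over its non-zero momentum components. Apply to $v$ a product of fields $Y(\ket{-\gamma_i},z_{i,c})$, with $1\le i\le\ell$ and $1\le c\le n_i$. In case (F), multiply the fields with $i=1$ by $1+\theta_cb(z_{1,c})$, where the $\theta_c$ are anticommuting variables. All coefficients of the result lie in $M$.

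Put $\Gamma=\sum n_i\gamma_i$. By Wick's theorem, the coefficient of $\ket{\nu-\Gamma}$ is an invertible series times the polynomial $v_\nu$ evaluated at
\[
a_{-n}=\sum_{i,c}(a,\gamma_i)z_{i,c}^{-n},\qquad b_{-r}=\pm\sum_c\theta_cz_{1,c}^{-r-1/2}.
\]
Power sums of bounded degree, even and odd, are algebraically independent when there are enough variables. Since the $\gamma_i$ form a basis, this coefficient is non-zero for all large $n_1,\dots,n_\ell$.

For $\nu\ne\nu'$, the difference $h_{\nu-\Gamma}-h_{\nu'-\Gamma}$ is a non-constant affine function of $\Gamma$. We may thus choose the $n_i$ so that the numbers $h_{\nu-\Gamma}$ are distinct. Let $\nu$ give the smallest one. Then $M$ contains an $L_0$-eigenvector in $\bigoplus_{\nu'}\F_{\nu'-\Gamma}$ with a non-zero component along $\ket{\nu-\Gamma}$. Its eigenvalue is $h_{\nu-\Gamma}$, so it is a multiple of $\ket{\nu-\Gamma}$.
\end{proof}

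\begin{proof}[Proof of Theorem~\ref{main}(1)]
Suppose that the radical $I$ of the invariant form is non-zero. It is $\sG$-stable, so $I\cap V^-\ne0$. By Lemma~\ref{reach} and \eqref{Vminus}, $I$ contains $\ket{-\gamma}$ for some $\gamma\in\La_+$. By Corollary~\ref{back} with $\mu=0$, a mode of $\chi_\gamma$ maps $\ket{-\gamma}$ to a non-zero vector of conformal weight $0$. So $I$ contains the vacuum, which is absurd. Hence $V$ is simple and self-dual. The kernel of $\ev$ is a proper ideal, so $\ev$ is injective.
\end{proof}

From now on we regard $V$ as a subalgebra of $A$.

\begin{corollary}\label{socle}
For antidominant $\mu\in\La^*$, the $V$-module $X_\mu$ generated by $\ket\mu$ is contained in every non-zero $V$-submodule of $A^{[\mu]}$. It is therefore the unique simple submodule, and it depends only on $\mu+\La$.
\end{corollary}

\begin{proof}
A non-zero submodule contains some $\ket\nu$ by Lemma~\ref{reach}. By \eqref{vo} it then contains $\ket{\nu-\gamma}$ for every $\gamma\in\La_+$. For suitable $\gamma$ we have $\nu-\gamma=\mu-\gamma'$ with $\gamma'\in\La_+$, and Corollary~\ref{back} applies.
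\end{proof}

This also proves Theorem~\ref{main}(4). If $p\ge2$ then $\varrho\ne0$, so $V\ne A$ by \eqref{L1a} and Lemma~\ref{cft}. As $V=X_0$ is the only simple submodule of $A$, the $V$-module $A$ is not completely reducible.

\subsection{Examples}
In case (F) with $\ell=1$ and $p\geq3$, the vector $\chi_{n\beta}$ is a multiple of $Q^{2n}\ket{-n\beta}$. It is the Neveu--Schwarz singular vector $\ket{\chi^+_{2n,p-1}}$ of \cite{BMRW} at $t=p$. Its grade is $n(p-1)$, which is also the number of factors in \eqref{prod}. The computation with Dixon's identity above is the case $n=1$.

In case (B) with $\Delta=A_2$ and $p=2$, put $y_i=(\beta_i,\mu-\varrho)$. For the highest root $\gamma=\beta_1+\beta_2$, the vector $\chi_\gamma$ has grade $4$ and
\[
\phi_{\chi_\gamma}\propto(y_1+1)(y_2+1)(y_1+y_2+1)(y_1+y_2+3).
\]

\section{$C_2$-cofiniteness}\label{SC2}

For a module $M$ over a vertex algebra $U$, let $C_2(M)$ be the span of the vectors $u_{(-2)}m$ with $u\in U$ and $m\in M$. It contains the coefficient of every positive power of $z$ in $Y(u,z)m$. In particular it contains $L_{-n}M$ for all $n\ge3$. The algebra $U$ is $C_2$-cofinite if $U/C_2(U)$ is finite-dimensional.

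\begin{proposition}\label{finite}
Let $U\subset A$ be a vertex subalgebra containing the conformal vector and the set $\mathcal E$. Let $\nu\in\La^*$, and view $M=A^{[\nu]}$ as a $U$-module. Then the image of $\F_\nu$ in $M/C_2(M)$ is finite-dimensional. It is zero if $(\gamma_i,\nu+\gamma_i)<0$ for some $i$.
\end{proposition}

The proof occupies the next two subsections. It uses neither the root system nor the group $\sG$.

\subsection{Reduction to finitely many variables}
Put $N_i=(\gamma_i,\nu+\gamma_i)$ and $E_i^\pm=E^\pm_{-\gamma_i}$. The field $Y(\ket{-\gamma_i},z)$ maps $\F_{\nu+\gamma_i}$ to $\F_\nu$ as $\pm z^{-N_i}E_i^-(z)E_i^+(z)$. So for every polynomial $v$ and every $n>N_i$, the coefficient of $z^n$ in $E^-_i(z)E_i^+(z)v$ lies in $C_2(M)$.

The vector $E_i^+(z)^{-1}v$ is a polynomial in $z^{-1}$. Substituting it for $v$, we find that the same holds for $E_i^-(z)v$. Define $e^{(i)}_n$ and $\tilde e_n$ by
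\[
E_i^-(z)=\sum_{n\ge0}(-z)^ne_n^{(i)},\qquad
\Bigl(\sum_{k\ge0}b_{-k-1/2}z^k\Bigr)E_1^-(z)=\sum_{n\ge0}(-z)^n\tilde e_n .
\]
We have shown that
\begin{equation}\label{trunc1}
e^{(i)}_n\F_\nu\subset C_2(M)\qquad\text{for }n>N_i.
\end{equation}
If $N_i<0$ we may take $n=0$, which proves the last claim of the proposition.

In case (F), repeat the argument with the field $b(z)Y(\ket{-\gamma_1},z)$. The annihilation part of $b(z)$ involves only negative powers of $z$, so its contribution lies in $C_2(M)$ by \eqref{trunc1}. Hence
\begin{equation}\label{trunc2}
\tilde e_n\F_\nu\subset C_2(M)\qquad\text{for }n>N_1.
\end{equation}

Choose a positive integer $N>\max_iN_i$. Let $\mathcal P$ be the algebra of polynomials in commuting variables $t_{i,c}$ and anticommuting variables $\theta_c$, where $1\le i\le\ell$ and $1\le c\le N$. The group $\mathfrak S=(\mathfrak S_N)^\ell$ permutes the index $c$ separately for each $i$, and its first factor permutes the pairs $(t_{1,c},\theta_c)$. Map $\F_\nu$ to $\mathcal P$ by
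\begin{equation}\label{dict}
(\gamma_i)_{-n}\mapsto\sum_ct_{i,c}^n,\qquad b_{-k-1/2}\mapsto\sum_c\theta_ct_{1,c}^k .
\end{equation}
Then $E_i^-(z)$ becomes $\prod_c(1-t_{i,c}z)$. So $e_n^{(i)}$ and $\tilde e_n$ become the elementary symmetric polynomials and their fermionic partners.

These elements generate $\F_\nu$ freely. The images of the $e_n^{(i)}$ with $1\le n\le N$ and of the $\tilde e_n$ with $n<N$ freely generate $\mathcal P^{\mathfrak S}$, and the other generators are sent to zero \cite{DLM}. By \eqref{trunc1} and \eqref{trunc2}, the map $\F_\nu\to M/C_2(M)$ therefore factors through $\mathcal P^{\mathfrak S}$.

\subsection{The Virasoro modes form a holonomic system}
For $n>0$, the mode $L_{-n}$ acts on the polynomial ring $\F_\nu$ as multiplication by $L_{-n}\ket\nu$ plus the derivation
\[
a_{-k}\mapsto k\,a_{-k-n},\qquad b_{-r}\mapsto(r+\tfrac n2)\,b_{-r-n}.
\]
Under \eqref{dict} it becomes the $\mathfrak S$-invariant operator
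\begin{equation}
\mathcal L_n=\sum_{i,c}t_{i,c}^{n+1}\frac{\partial}{\partial t_{i,c}}+\frac{n+1}{2}\sum_ct_{1,c}^n\,\theta_c\frac{\partial}{\partial\theta_c}+g_n,
\end{equation}
where $g_n\in\mathcal P^{\mathfrak S}$ is the image of $L_{-n}\ket\nu$. The image of $\F_\nu$ in $M/C_2(M)$ is thus a quotient of
\[
\mathcal P^{\mathfrak S}\Big/\sum_{n\ge3}\mathcal L_n\mathcal P^{\mathfrak S}=\Bigl(\mathcal P\Big/\sum_{n\ge3}\mathcal L_n\mathcal P\Bigr)^{\mathfrak S}.
\]
The following lemma completes the proof of Proposition~\ref{finite}.

\begin{lemma}
The space $\mathcal P/\sum_{n\ge3}\mathcal L_n\mathcal P$ is finite-dimensional.
\end{lemma}

\begin{proof}
Rename the commuting variables $t_1,\dots,t_K$ and let $\mathcal D$ be their Weyl algebra. Expanding in the $\theta_c$, we write $\mathcal P=\C[t]^r$. Each $\mathcal L_n$ is an $r\times r$ matrix over $\mathcal D$ of order one. Its principal symbol is the scalar $\sum_at_a^{n+1}\xi_a$. The characteristic variety of the right $\mathcal D$-module
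\[
\mathcal M=\mathcal D^r\Big/\sum_{n\ge3}\mathcal L_n\mathcal D^r
\]
is therefore contained in the set of $(t,\xi)$ with $\sum_at_a^{n+1}\xi_a=0$ for all $n\ge3$.

By the Vandermonde determinant, these equations say that $\sum_{a:\,t_a=x}\xi_a=0$ for every $x\ne0$. Stratify $\C^K$ according to which coordinates vanish and which coincide. On a stratum of dimension $k$, the coordinates take $k$ distinct non-zero values, so $\xi$ satisfies $k$ independent linear equations. The characteristic variety thus has dimension at most $K$, and $\mathcal M$ is holonomic.

By Bernstein's theorem, the direct image of a holonomic module to a point is finite-dimensional \cite[\S3.2]{HTT}. In particular, $\mathcal M\otimes_{\mathcal D}\C[t]$ is finite-dimensional. This is the space in the statement.
\end{proof}

\subsection{From lattice modules to $V$}\label{sdual}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
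The contragredient $A'$ is a simple $A$-module. By \eqref{L1a}, the dual of $\F_{-\nu}$ has momentum $2\varrho+\nu$, so $A'\cong A^{[2\varrho]}$. Restricting linear forms from $A$ to $V$, and using Theorem~\ref{main}(1), we obtain a surjection of $V$-modules
\begin{equation}\label{surj}
A^{[2\varrho]}\cong A'\longrightarrow V'\cong V.
\end{equation}
The invariant form pairs $V_\nu$ with $V_{-\nu}$, so \eqref{surj} maps $\F_{2\varrho+\nu}$ onto $V_\nu$.

Let $R=V/C_2(V)=\bigoplus_\nu R_\nu$. By Proposition~\ref{finite}, each $R_\nu$ is finite-dimensional, and $R_\nu\ne0$ implies
\begin{equation}\label{cone}
-(\gamma_i,\nu)\le(\gamma_i,2\varrho+\gamma_i)\qquad\text{for all }i.
\end{equation}
Since $\sG$ acts on $R$, the set of weights of $R$ is $W$-stable. Each $W$-orbit contains a weight $\nu\in-\La_+$, and for this weight the left-hand sides of \eqref{cone} are non-negative. As the $\gamma_i$ form a basis, only finitely many such $\nu$ satisfy \eqref{cone}. Hence $R$ is finite-dimensional.
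\end{proof}

\subsection{A criterion without a group action}
The group was used above only to bound the momenta in the remaining directions. In the bosonic case it can be dispensed with.

\begin{proposition}\label{criterion}
Let $A$ be the vertex algebra of any positive-definite even lattice $\La$, with the conformal vector defined by some $\varrho\in\La^*$. Let $U=\bigoplus_\nu U_\nu\subset A$ be a momentum-graded conformal subalgebra containing $\ket{-\gamma_1},\dots,\ket{-\gamma_\ell}$, where the $\gamma_i\in\La$ form a basis of $\h$. Suppose that $U$ has a non-degenerate invariant bilinear form that pairs $U_\nu$ only with $U_{-\nu}$. Then $U$ is $C_2$-cofinite.
\end{proposition}

\begin{proof}
The surjection \eqref{surj} and Proposition~\ref{finite} apply as before, so it suffices to bound the momenta in $A'/C_2(A')$. By self-duality, $U$ contains non-zero vectors of all the momenta $\pm\gamma_i$. It is therefore enough to prove the following claim. If $0\ne u\in U_\beta$, then $\F_\nu\subset C_2(A')$ whenever $(\beta,\nu)$ exceeds a constant depending only on $u$.

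Let $\xi$ be a non-zero homogeneous linear form on $\F_\nu$ that vanishes on $C_2(A')\cap\F_\nu$. Write $u=S\ket\beta$. On $\F_{\nu-\beta}$ we have
\[
Y(u,z)=\pm z^{(\beta,\nu-\beta)}E^-_\beta(z):\!S(z)\!:E^+_\beta(z),
\]
where $S(z)$ is a differential polynomial in the bosons. Removing $E^+_\beta(z)$ as before, we see that $z^{(\beta,\nu-\beta)}\,\xi\, E_\beta^-(z):\!S(z)\!:$ contains no positive power of $z$.

Regard linear forms as polynomials in the modes $a_n$ with $n>0$. The negative modes then act as derivations and the zero modes as scalars. The part of highest polynomial degree in $\xi\,E_\beta^-(z):\!S(z)\!:$ is the product of that of $\xi$ and that of $S$, the latter being evaluated on the series $\sum_{n>0}a_nz^{-n-1}$. The derivatives of these series are algebraically independent. So the second factor is a non-zero series in $z^{-1}$, whose leading power $z^{-d}$ depends only on $u$. Hence $(\beta,\nu-\beta)\le d$, which proves the claim.
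\end{proof}

The joint kernel of screening charges with linearly independent momenta $\sigma_i\in\La^*$ contains $\ket{-\gamma}$ whenever $(\gamma,\sigma_i)\le0$ for all $i$. For such kernels, only the existence of the bilinear form has to be checked.

\section{The spectrum}\label{Sspec}

Since $V$ is $C_2$-cofinite, its Zhu algebra is finite-dimensional and its simple modules have finite-dimensional $L_0$-eigenspaces \cite{Zhu,ABD}. We use Zhu's theory for superalgebras as in \cite{KWang}. Let $o(u)$ denote the mode of $u$ that preserves conformal weights, with $o(u)=0$ if the weight of $u$ is not an integer.

\subsection{Integrality of the highest weights}
The following statement is proved in Appendix~\ref{App}.

\begin{proposition}\label{zhu}
The map $u\mapsto\phi_u$ identifies the Zhu algebra of $V^{\sG}$ with the algebra of polynomials on $\h$ that are invariant under the shifted action of $W$.
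\end{proposition}

Let $M$ be a simple $V$-module and let $M_0$ be its lowest $L_0$-eigenspace. By the proposition, there exist $0\ne m\in M_0$ and $\mu\in\h$ such that
\begin{equation}\label{eigen}
o(u)\,m=\phi_u(\mu)\,m\qquad\text{for all }u\in V^{\sG}.
\end{equation}
The weight $\mu$ may be replaced by any element of its shifted $W$-orbit.

\begin{lemma}\label{integral}
The weight $\mu$ lies in $\La^*$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the highest root, so that $U_\gamma\subset V$ is a copy of the adjoint representation, of conformal weight $d=h_{-\gamma}$. For $u,v\in U_\gamma$, the coefficient of $z^{-2d}$ in $Y(u,z)v$ is a multiple of the vacuum. This defines a $\sG$-invariant pairing on $U_\gamma$. It is non-zero by Corollary~\ref{back}, hence non-degenerate. Let $(u_k)$ be a basis of $U_\gamma$ with momenta $\nu_k$, and let $(u^k)$ be the dual basis. The series
\[
\Omega(z)=\sum_kY(u_k,z)u^k
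\]
has its coefficients in $V^{\sG}$.

Choose a linear form $\xi$ on $M$ that vanishes on the higher $L_0$-eigenspaces and satisfies $\xi(m)=1$. By \eqref{eigen},
\[
\phi_{\Omega(z)}(\mu)=\sum_k\xi\bigl(Y(Y(u_k,z)u^k,1)\,m\bigr).
\]
By associativity, the right-hand side is the Laurent expansion at $z=0$ of a rational function.

We now compute the left-hand side in $A$. The series $Y(u_k,z)u^k$ equals $E^-_{\nu_k}(z)$ times a polynomial in $z^{\pm1}$, the negative modes, and the creation parts of the free fields and their derivatives. By \eqref{specE},
\[
\phi_{\Omega(z)}(\mu)=\sum_k(1+z)^{(\nu_k,\mu)}R_k(z),
\]
where each $R_k$ is rational. By the choice of dual bases, $R_k(z)=z^{-2d}(1+O(z))$.

Group the terms according to the class of $(\nu_k,\mu)$ in $\C/\Z$. No group sums to zero, because all the leading coefficients equal $1$. Powers of $1+z$ whose exponents lie in distinct classes are linearly independent over $\C(z)$. As the total is rational, every $(\nu_k,\mu)$ is an integer. The $\nu_k$ include all the roots, so $\mu\in\La^*$.
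\end{proof}

\subsection{Classification of the simple modules}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
The modules $X_\mu$ were constructed in Corollary~\ref{socle}.

\emph{Every simple module occurs.} Let $M$, $m$ and $\mu$ be as in \eqref{eigen}. By Lemma~\ref{integral} we may take $\mu\in\La^*$ antidominant. Then $\ket\mu\in X_\mu$, and $o(u)\ket\mu=\phi_u(\mu)\ket\mu$ for all $u\in V^{\sG}$. Let $X^\circ$ be the $L_0$-eigenspace of $X_\mu$ that contains $\ket\mu$. Suppose that $M\not\cong X_\mu$, and consider the affine subspace
\[
Z=\bigl\{u\in V\ :\ o(u)|_{M_0}=\mathrm{id},\quad o(u)|_{X^\circ}=0\bigr\}.
\]

This set is not empty. Indeed, by the density theorem, some element of the algebra of modes acts as the identity on $M_0$ and as zero on $X^\circ$. We may replace it by its component of degree zero. On these two finite-dimensional spaces, such an element acts as $o(u)$ for a single $u\in V$, by associativity \cite{DoLiMa}.

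The set $Z$ is also $\sG$-stable. The connected group $\sG$ acts algebraically on the finite-dimensional Zhu algebra of $V$, so it fixes each maximal ideal. The twist of a simple module by an element of $\sG$ is therefore isomorphic to that module, and any such isomorphism preserves the $L_0$-eigenspaces.

Averaging over a maximal compact subgroup of $\sG$ now gives $u\in Z\cap V^{\sG}$. Acting on $m$ gives $\phi_u(\mu)=1$, and acting on $\ket\mu$ gives $\phi_u(\mu)=0$. This contradiction shows that $M\cong X_\mu$.

\emph{The modules are distinct.} Suppose that an isomorphism $X_\mu\to X_{\mu'}$ sends $\ket\mu$ to $v=\sum_\nu v_\nu$. Here the $v_\nu\in\F_\nu$ are non-zero, of grade at most $d$, and $\nu\in\mu'+\La$. Let $\gamma\in\La_+$. By \eqref{vo}, the order at $z=0$ of $Y(\ket{-\gamma},z)v_\nu$ lies between $-(\gamma,\nu)-d$ and $-(\gamma,\nu)$. Terms with different $\nu$ cannot cancel. The order of $Y(\ket{-\gamma},z)\ket\mu$ is $-(\gamma,\mu)$. Hence
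\[
\bigl|(\gamma,\mu)-\max_\nu(\gamma,\nu)\bigr|\le d .
\]
Replacing $\gamma$ by its multiples gives $(\gamma,\mu)=\max_\nu(\gamma,\nu)$ for all $\gamma\in\La_+$. Finitely many hyperplanes cannot cover $\La_+$, so $\mu$ is one of the $\nu$. Thus $\mu\in\mu'+\La$.
\end{proof}

\begin{corollary}\label{lowest}
The lowest conformal weight of $X_\mu$ is the minimum of $h_\nu$ over the antidominant $\nu\in\mu+\La$.
\end{corollary}

\begin{proof}
Each such $\ket\nu$ lies in $X_\mu$. Conversely, the proof above, applied to $M=X_\mu$, produces an antidominant $\nu\in\mu+\La$ for which \eqref{eigen} holds with $\nu$ in place of $\mu$. Taking for $u$ the conformal vector shows that the lowest weight is $h_\nu$.
\end{proof}

\subsection{Examples}
For $\ell=1$, the theorem gives $2p$ simple modules in case (B) and $p$ in case (F), in agreement with \cite{AM1,AM2}. For $\Delta=C_\ell$ and $p=1$, the lattice is $D_\ell$ and the central charge is $-2\ell$. We obtain four simple modules, as found in \cite{Abe}.

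For $\Delta=A_2$ and $p=2$, the central charge is $-10$ and there are twelve simple modules. By Corollary~\ref{lowest}, their lowest conformal weights are $-\frac12$ and $0$, each occurring once, and $-\frac13,\frac16,\frac23,1,\frac53$, each occurring twice. For $\Delta=E_8$ and $p=2$, far below the range $p\ge29$ of \cite{Sug2}, the algebra $V$ is simple and $C_2$-cofinite and has $256$ simple modules.

\appendix

\section{The invariant subalgebra}\label{App}

We prove Proposition~\ref{zhu} by showing that $V^{\sG}=\bigcap_i\ker Q_i|_{\F_0}$ is no larger for integer $p$ than for generic $p$. Two published results are used.

\begin{itemize}
\item[(I)] Let $\ell=1$ and let $p$ be a positive integer, odd in case (F). Then $\ker Q_1|_{\F_0}$ is the vertex algebra generated by $T$ in case (B), and by $T$ and the $N=1$ supercurrent in case (F). This is part of the structure theory of Fock modules \cite{FFu2,IK}; see also \cite{AM1,AM2}.
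\item[(II)] Let $p$ be a generic complex number. The joint kernel of the maps $Q_i\colon\F_0\to\F_{\beta_i}$ is the principal W-algebra of type $\Delta$ in case (B) \cite{FFr}, and of type $\mathfrak{osp}(1|2\ell)$ in case (F) \cite{Gen,KW}. It is freely generated by even fields whose weights are the degrees of $W$, together with one odd field of weight $\ell+\frac12$ in case (F).
\end{itemize}

Filter $\F_0$ by giving degree $1$ to each $a_{-n}$ and degree $\frac12$ to each $b_{-r}$. Contractions lower the degree. So $\gr\F_0$ is the algebra $J(\mathcal O)$ of differential polynomials generated by
\[
\mathcal O=\C[\h]\otimes\textstyle\bigwedge[\psi],
\]
where $\psi$ is the symbol of $b$. Let $W$ act on $\psi$ through the character that equals $-1$ on the fermionic simple reflection and $1$ on the others. Then $\mathcal O^W$ is freely generated by basic invariants $P_1,\dots,P_\ell$ of $\C[\h]$ and, in case (F), by the odd element $P_0=\epsilon_1\cdots\epsilon_\ell\,\psi$. For a subgroup $W'\subset W$, let $J(\mathcal O^{W'})\subset J(\mathcal O)$ be the differential subalgebra generated by $\mathcal O^{W'}$.

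\begin{lemma}\label{grV}
We have $\gr V^{\sG}=J(\mathcal O^W)$.
\end{lemma}

\begin{proof}
By (I), $\ker Q_i|_{\F_0}$ is generated by the free fields that do not occur in $Q_i$, together with a Virasoro field of symbol $\beta_i^2$ (up to a factor). If $\beta_i$ is fermionic there is also a supercurrent of symbol $\beta_i\psi$. These symbols freely generate $\mathcal O^{s_i}$, and their derivatives are algebraically independent. Hence $\gr\ker Q_i=J(\mathcal O^{s_i})$.

Let $f\in\gr V^{\sG}$. It lies in every $J(\mathcal O^{s_i})$, so it is $W$-invariant. It therefore lies in $J(\mathcal O^{s_\alpha})$ for every root $\alpha$. The inclusion $\mathcal O^W\subset\mathcal O$ is \'etale away from the reflection hyperplanes, and forming differential polynomials commutes with \'etale extensions. So $f$ is a polynomial in $P_0$ and the derivatives of $P_0,\dots,P_\ell$, with coefficients that are rational functions on $\h/W$, regular away from the discriminant.

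The inclusion $\mathcal O^W\subset\mathcal O^{s_\alpha}$ is \'etale at the generic point of the hyperplane $\alpha=0$. The coefficients are thus regular at the generic points of the discriminant too, and hence they are polynomials. This proves $\gr V^{\sG}\subset J(\mathcal O^W)$.

In each conformal weight, the matrices of the maps $Q_i\colon\F_0\to\F_{\beta_i}$ depend polynomially on $\sqrt p$. The joint kernel at any value of $p$ is therefore at least as large as the generic one. By (II), the generic kernel has the same character as $J(\mathcal O^W)$. So the inclusion is an equality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{zhu}]
By Lemma~\ref{grV}, $V^{\sG}$ is strongly generated by homogeneous vectors $u_i$ with symbols $P_i$. The odd generator $u_0$ has half-integer weight, so it vanishes in the Zhu algebra. That algebra is therefore spanned by the ordered monomials in the classes of $u_1,\dots,u_\ell$.

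The map $u\mapsto\phi_u$ records the action of $o(u)$ on the vectors $\ket\mu$, so it defines a homomorphism from the Zhu algebra to $\C[\h]$. Its image consists of shifted invariants, by Lemma~\ref{reflect} with $\nu=0$. Finally, $\phi_{u_i}$ equals $P_i$ plus terms of lower degree. The $\phi_{u_i}$ are thus algebraically independent and generate all the shifted invariants, so the homomorphism is an isomorphism onto that algebra.
\end{proof}

\end{document}
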